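# The sharp $L^p$ range of the Bergman projection on bounded symmetric domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every irreducible bounded symmetric domain, in both its bounded and its Siegel realization, we determine all $\alpha,\beta$ and $1<p<\infty$ for which the weighted Bergman projection $P_\beta$ is bounded on $L^p(\mu_\alpha)$. For tube domains this proves the conjecture stated by Békollé, Bonami, Garrigós, Ricci and Sehba, which was open in every rank $r\ge3$. The main step is a decoupling inequality for families of Fock spaces in which time is a Heisenberg group. We prove it from scratch by an entropy argument.

## 1. Introduction

Let $P_\beta$ be the orthogonal projection onto the holomorphic functions in a weighted space $L^2(\mu_\beta)$. When is it bounded on $L^p(\mu_\alpha)$? Forelli and Rudin [FR] studied this question on the ball. Bommier-Hato, Engliš and Youssfi [BEY] studied it for generalized Fock spaces, and the cases they left open were settled in [CFP]. In those settings, estimates for the size of the kernel suffice. On symmetric domains of higher rank the oscillation of the kernel matters, and the question has remained open. We answer it.

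Let $\mathcal D$ be an irreducible bounded symmetric domain in its standard circular realization, with rank $r$ and characteristic multiplicities $a,b$. It is of tube type exactly when $b=0$. Put
$$m=\tfrac12(r-1)a,\qquad \mathfrak g=2m+b+2 .$$
The Bergman kernel is $c\,\mathsf h(z,w)^{-\mathfrak g}$, where $\mathsf h$ is the Jordan triple determinant. For matrix balls, $\mathsf h(z,w)=\det(I-zw^*)$. Let $d\mu_\alpha=\mathsf h(z,z)^\alpha dz$. For $\beta>-1$, the projection $P_\beta$ has kernel $c_\beta\mathsf h^{-\beta-\mathfrak g}$ with respect to $\mu_\beta$.

The corresponding objects on the Siegel realization $D$ are recalled in §3. Boundedness means an a priori estimate for bounded, compactly supported functions. Define
$$\mathsf s(p)=\max\{0,\ m(p/2-2),\ m(p-3)-b-1\}.$$

**Theorem 1.** *Let $1<p<\infty$, $\alpha\in\mathbb R$ and $\beta>-1$. On $\mathcal D$, and also on $D$, the projection $P_\beta$ is bounded on $L^p(\mu_\alpha)$ if and only if*
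$$\frac{\mathsf s(p)}p<\frac{\alpha+1}p<\beta+1-\frac{\mathsf s(p')}{p'}.\tag{1}$$

**Corollary 2.** *Let $r\ge2$ and $\alpha>-1$. Then $P_\alpha$ is bounded on $L^p(\mu_\alpha)$ if and only if $p_c'<p<p_c$, where*
$$p_c=\min\Big\{3+\frac{\alpha+b+2}m,\ \ 4+\frac{2(\alpha+1)}m\Big\}.$$

For the unweighted projection this gives the following values, with $r\ge2$.

| Domain | $p_c$ |
|---|---|
| $r\times s$ matrices, $r\le s$ | $3+\min(s-r+2,\,r+1)/(r-1)$ |
| symmetric $r\times r$ matrices | $3+4/(r-1)$ |
| skew-symmetric matrices of size $2r$ | $3+1/(r-1)$ |
| skew-symmetric matrices of size $2r+1$ | $3+2/(r-1)$ |
| Lie ball of dimension $\ell\ge3$ | $3+4/(\ell-2)$ |
| exceptional, dimension 16 | $14/3$ |
| exceptional, dimension 27 | $13/4$ |

On a product domain the projection is bounded exactly when it is bounded on each factor. So the result covers all bounded symmetric domains.

### Previous results

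The following results concern $\alpha=\beta$ and $p\ge2$.

- Békollé and Bonami [BB] showed that the range is a bounded interval for Lie balls and for tubes over light cones.
- On general tube domains, boundedness was known for $p<3+(\alpha+1)/m$ [BBPR, BBG], and $p<p_c$ was known to be necessary [BBGR]. Sufficiency of $p<p_c$ is Conjecture 1 of [BBGRS], where the parameter is $\nu=\alpha+m+1$.
- For light cones ($r=2$, $b=0$), the conjecture follows from [BBGR] and the decoupling theorem of Bourgain and Demeter [BD]; see [BGN].
- For non-tube Siegel domains, the sufficient ranges of [N, BGN] are those of the associated tube. They do not improve with $b$.

Calzi and Peloso [CP1, CP2] give necessary conditions and equivalent formulations for general $\alpha,\beta$. They record in [CP2] that the sharp range is essentially known only for tubes over light cones.

### What is new

The new assertion is the sufficiency of (1). To my knowledge it was open for every domain of rank at least three and for every non-tube domain of rank two. By the equivalences in [BBGRS], it has two further consequences on every irreducible symmetric tube domain of rank at least two:

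- Hardy's inequality for the Box operator holds, for $p\ge2$, exactly when $p<p_c$.
- The natural map $A^{p'}_\alpha\to(A^p_\alpha)^*$ of Bergman spaces is an isomorphism exactly when $p_c'<p<p_c$.

Mixed norms and non-symmetric homogeneous domains are not treated here.

The link between this problem and decoupling is due to [BBGR]. Euclidean decoupling in the central variables does not detect $b$, so we prove a new inequality, Theorem 7. For $b=0$ and rank two it is a form of the $\ell^p$ decoupling of [BD], which we do not use. We derive it from an incidence inequality for positive measures, Theorem 3, which is related to the estimates for well-spaced tubes in [GSW]. The passage between $L^q$ and entropy inequalities follows the idea of [CC]. The use of submodularity is analogous to the systems of inequalities in [EMM].

## 2. An incidence inequality

Put $n=b+1$. Let $N=\mathbb R\times\mathbb C^b$ be the Heisenberg group, with
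$$(t,v)(t',v')=(t+t'+2\operatorname{Im}(v|v'),\,v+v'),\qquad |(t,v)|=(t^2+|v|^4)^{1/2}.$$
Then $|\zeta^{-1}\zeta'|^{1/2}$ is a metric, and $\{|\zeta|\le y\}$ has measure $cy^n$. Let $\delta_y(t,v)=(yt,y^{1/2}v)$. Let $B=N\rtimes\{a_y:y>0\}$, where $a_y\zeta a_y^{-1}=\delta_y\zeta$.

Suppose that $B$ acts linearly and continuously on a Euclidean space $W=W_1\oplus W_2\oplus W_3$, with $\dim W_1=\dim W_3=d$. Let $L_\zeta:W_1\to W_3$ be the corresponding block of $\zeta\in N$. Assume that
$$a_y=\operatorname{diag}(y^{-1/2},1,y^{1/2}),\qquad |L_\zeta w|\ge c|\zeta||w|.\tag{2}$$
Every element of $B$ then has determinant one. Fix $q\ge1$, and let $\mathbb B$ be the unit ball of $W$. For a finite positive measure $\nu$ on $W$, set
$$\mathcal I_g(\nu)=\int_W\nu(x+g\mathbb B)^q\,dx .$$

**Theorem 3.** *For $R\ge1$ and $\varepsilon>0$,*
$$\int_{|\zeta|\le1}\mathcal I_{\zeta a_{1/R}}(\nu)\,d\zeta\le C_\varepsilon R^{\varepsilon+((q-1)d/2-n)_+}\,\mathcal I_1(\nu).$$

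All random variables below take finitely many values. We write $H$ for Shannon entropy and $I$ for mutual information. We use the chain rule, the fact that conditioning decreases entropy, and Gibbs' inequality
$$H(X)+\mathbb E\log f(X)\le\log\textstyle\sum_x f(x).$$
Equality holds when the law of $X$ is proportional to $f$.

Fix a large integer $\Lambda$. In this section, constants $C$ do not depend on $\Lambda$. Let $\Gamma$ be a maximal subset of $\{|\zeta|\le1\}$ whose distinct points satisfy $|\gamma^{-1}\gamma'|\ge1/\Lambda$. Put $\varrho(\gamma,\gamma')=(\Lambda^{-1}+|\gamma^{-1}\gamma'|)^{-1}$. Counting points in dyadic balls gives
$$\#\Gamma\le C\Lambda^n,\qquad \sum_{\gamma'\in\Gamma}\varrho(\gamma,\gamma')^n\le C\Lambda^n\log\Lambda.\tag{3}$$

In orthonormal coordinates adapted to the $W_i$, let $[x]_j=\lfloor\Lambda^{-j}x\rfloor$. Thus $[x]_j$ determines $[x]_{j+1}$. We average entropy over many scales:
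$$\bar H(X\mid\cdot)=\frac1\Lambda\sum_{j=1}^{\Lambda}H([X]_j\mid\cdot).$$

**Lemma 4.** *Let $X\in W$ and $\gamma=(\gamma_1,\gamma_2)\in\Gamma^2$ have any joint law, and let $g=\gamma_1a_{1/\Lambda}\gamma_2a_{1/\Lambda}$. Then*
$$\bar H(X\mid\gamma)-\bar H(g^{-1}X\mid\gamma)\le d\log\Lambda-\frac dnH(\gamma_1\mid X)+C\log\log\Lambda .$$

*Proof.* Write $g=\zeta a_{\Lambda^{-2}}$ with $\zeta=\gamma_1\delta_{1/\Lambda}\gamma_2$, and let $Y=(Y_1,Y_2,Y_3)=\zeta^{-1}X$. Since $\zeta$ stays in a fixed compact set, $H([X]_j\mid\gamma)\le H([Y]_j\mid\gamma)+C$. Also
$$[g^{-1}X]_j=([Y_1]_{j+1},[Y_2]_j,[Y_3]_{j-1}).$$
Put $T_j=([Y_1]_{j+1},[Y_2]_j,[Y_3]_j)$ and
$$A_j=H([Y_3]_j\mid[Y]_{j+1},\gamma),\qquad B_j=H([Y]_j\mid T_j,\gamma).$$
Note that $0\le A_j\le d\log\Lambda$. Both $[Y]_j$ and $[g^{-1}X]_j$ determine $T_j$, so
$$H([Y]_j\mid\gamma)-H([g^{-1}X]_j\mid\gamma)=B_j-H([Y_3]_{j-1}\mid T_j,\gamma)\le B_j-A_{j-1}.\tag{4}$$

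Let $\gamma'$ be a conditionally independent copy of $\gamma$ given $X$, and define $\zeta',Y'$ accordingly. Put $E_j=I([Y]_j;\gamma'\mid[Y]_{j+1},\gamma)$. The chain rule gives $\sum_jE_j\le H(\gamma')\le C\log\Lambda$. Since $[Y]_j$ determines $T_j$, and $T_j$ determines $[Y]_{j+1}$,
$$\begin{aligned}B_j&\le E_j+H([Y]_j\mid T_j,\gamma,\gamma')\\&\le E_j+H([Y_3']_j\mid[Y]_{j+1},\gamma,\gamma')+H([Y]_j\mid T_j,[Y'_3]_j,\gamma,\gamma').\end{aligned}$$

The data $[Y]_{j+1},\gamma,\gamma'$ leave at most $C$ possibilities for $[Y']_{j+1}$. Moreover $(X,\gamma')$ has the same law as $(X,\gamma)$. So the middle term is at most $A_j+C$.

For the last term, $Y_3'$ equals $L_{\zeta'^{-1}\zeta}Y_1$ plus a bounded linear function of $(Y_2,Y_3)$. By (2), the conditioning confines $Y_1$ to a set of diameter at most
$$C\Lambda^j\min(\Lambda,|\zeta'^{-1}\zeta|^{-1})\le C\Lambda^j\varrho(\gamma_1,\gamma_1').$$
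So the last term is at most $d\,\mathbb E\log\varrho(\gamma_1,\gamma_1')+C$. Gibbs' inequality and (3) give
$$n\,\mathbb E\log\varrho(\gamma_1,\gamma'_1)\le\log(C\Lambda^n\log\Lambda)-H(\gamma_1'\mid\gamma_1),$$
and $H(\gamma_1'\mid\gamma_1)\ge H(\gamma_1'\mid\gamma_1,X)=H(\gamma_1\mid X)$.

Insert these bounds in (4) and average over $j$. The terms $A_j-A_{j-1}$ telescope. Together with the $E_j$ they contribute $O(\Lambda^{-1}\log\Lambda)$. ∎

*Proof of Theorem 3.* At the cost of a constant $C_\Lambda$, assume that $R=\Lambda^\ell$ with $\ell\ge2$. For $\gamma\in\Gamma^\ell$, put $g_i=\gamma_1a_{1/\Lambda}\cdots\gamma_ia_{1/\Lambda}$.

Take any joint law of $(X,\gamma)$, and let $\mathsf H_i=\bar H(g_i^{-1}X\mid\gamma_{\le i})$. Lemma 4, applied conditionally on $\gamma_{\le i}$, gives
$$\mathsf H_i-\mathsf H_{i+2}\le I(X;\gamma_{i+1},\gamma_{i+2}\mid\gamma_{\le i})+d\log\Lambda-\frac dnH(\gamma_{i+1}\mid X,\gamma_{\le i})+C\log\log\Lambda .$$
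We have $|\mathsf H_i-\mathsf H_{i+1}|\le C_\Lambda$, and $\bar H$ differs from the entropy at scale $j=0$ by at most $C_\Lambda$. Sum over $0\le i\le\ell-2$ and divide by two. With $Z_0=[X]_0$ and $Z=[g_\ell^{-1}X]_0$, we obtain
$$H(Z_0)-H(Z\mid\gamma)\le I(X;\gamma)+\frac d2\log R-\frac d{2n}H(\gamma\mid X)+\mathrm{Err},\tag{5}$$
where $\mathrm{Err}=C\ell\log\log\Lambda+C_\Lambda$.

Now define
$$\Sigma_0=\sum_z\nu\{x:[x]_0=z\}^q,\qquad\Sigma=\sum_{\gamma\in\Gamma^\ell}\sum_z\nu\{x:[g_\ell^{-1}x]_0=z\}^q .$$
Then $\Sigma_0\approx\mathcal I_1(\nu)$. By maximality of $\Gamma$, each $|\zeta|\le1$ satisfies $\zeta a_{1/R}=g_\ell\zeta'$ for some $\gamma\in\Gamma^\ell$ and some $|\zeta'|\le1$. For fixed $\gamma$, such $\zeta$ form a set of measure at most $CR^{-n}$. So the integral in the theorem is at most $CR^{-n}\Sigma$.

Only finitely many partitions of $W$ occur in $\Sigma$ and $\Sigma_0$. To compare the two sums we may therefore take $\nu$ atomic and, by monotone convergence, finitely supported. Choose the law
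$$\mathbb P(x,\gamma)=\Sigma^{-1}\,\nu\{x\}\ \nu\{x':[g_\ell^{-1}x']_0=[g_\ell^{-1}x]_0\}^{q-1}.$$
Equality holds in Gibbs' inequality for $(Z,\gamma)$, and for $X$ given $(Z,\gamma)$. This gives the first line below. Gibbs' inequality for $Z_0$, and for $X$ given $Z_0$, gives the second:
$$\begin{aligned}\log\Sigma&=H(\gamma)-(q-1)H(Z\mid\gamma)+qH(X\mid\gamma)+q\,\mathbb E\log\nu\{X\},\\ \log\Sigma_0&\ge-(q-1)H(Z_0)+qH(X)+q\,\mathbb E\log\nu\{X\}.\end{aligned}$$
Subtract and use (5). With $s=(q-1)d/2$, this yields
$$\log(\Sigma/\Sigma_0)\le(1-s/n)H(\gamma\mid X)+s\log R+C\,\mathrm{Err}.$$
Since $0\le H(\gamma\mid X)\le n\log R+C\ell$, the right side is at most $\max(n,s)\log R+C\,\mathrm{Err}$. For $\Lambda$ large, $C\,\mathrm{Err}\le\varepsilon\log R+C_\Lambda$. ∎

## 3. Symmetric Siegel domains

We recall standard structure theory; see [FK, Chapters IV, VI, VII] and [L, §10].

Let $V$ be a simple Euclidean Jordan algebra with unit $e$, cone $\Omega$, determinant $\Delta$ and Jordan frame $c_1,\dots,c_r$. Its off-diagonal Peirce spaces have dimension $a$. The form $\langle x,y\rangle=\operatorname{tr}(xy)$ is extended bilinearly to $V_{\mathbb C}$.

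Let $\rho$ be a unital Jordan representation of $V$ by self-adjoint operators on a Hermitian space $U$, with $\dim_{\mathbb C}\rho(c_j)U=b$. Define $\Phi$ by $\langle\Phi(u,v),x\rangle=(\rho(x)u|v)$. For $Z=(z,u)$ and $\tilde Z=(\tilde z,\tilde u)$ in $V_{\mathbb C}\times U$, put
$$Q(Z,\tilde Z)=\frac{z-\bar{\tilde z}}{2i}-\Phi(u,\tilde u).$$
For suitable such data, the Siegel realization is $D=\{Z:Q(Z,Z)\in\Omega\}$, with base point $o=(ie,0)$. Symmetry of $D$ gives
$$\rho(\Phi(v,u))v=0\qquad(v\in\rho(c_k)U,\ u\in\rho(c_j)U,\ j\ne k).\tag{6}$$
Indeed, the left side is the Jordan triple product $\{v,u,v\}$, which vanishes by the Peirce rules.

On $D$ we have $d\mu_\alpha=\Delta(Q(Z,Z))^\alpha dZ$, and $P_\beta$ has kernel
$$K=c\,\Delta(Q)^{-\beta-\mathfrak g}=c'\int_\Omega e^{-2\langle Q,\xi\rangle}\Delta(\xi)^{\beta+\mathfrak g-m-1}d\xi.\tag{7}$$

### The affine group

The translations
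$$\mathbf n(x,v)(z,u)=(z+x+2i\Phi(u,v)+i\Phi(v,v),\,u+v),\qquad x\in V,\ v\in U,$$
preserve $Q$. They satisfy $\mathbf n(x,v)\mathbf n(\tilde x,\tilde v)=\mathbf n(x+\tilde x+2\operatorname{Im}\Phi(v,\tilde v),v+\tilde v)$.

Let $e_k=c_1+\dots+c_k$. Let $V_k$ be the Peirce subalgebra with unit $e_k$, let $\Omega_k$ be its cone, and let $U_k=\rho(e_k)U$. The Siegel domain $D_k\subset (V_k)_{\mathbb C}\times U_k$ embeds in $D$ by adding $i(e-e_k)$. For fixed $k$, write $c=c_k$ and
$$V_k=V'\oplus V''\oplus\mathbb Rc,\qquad U_k=U'\oplus U'',\qquad V'=V_{k-1},\quad U'=U_{k-1}.$$
Then $\dim V''=2m_k$, where $m_k=(k-1)a/2\le m$. Primes also denote components in these decompositions. We use two families of linear automorphisms of $D$.

- **Shears.** For $w\in V''$, the Frobenius transformation $\tau(w)$ satisfies $\tau(w)\tau(s)=\tau(w+s)$. On $V_k\times U_k$,
$$\tau(w)(x'+x''+tc)=(x'+2wx''+tw^2)'+(x''+tw)+tc,\qquad\tau(w)u=u+\rho(w)u''.$$
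- **Dilations.** The map $a_y$ acts by $1,y^{1/2},y$ on the Peirce $0,\frac12,1$ spaces of $c$. In particular it acts by $1,y^{1/2},y$ on $V',V'',\mathbb Rc$, and by $1,y^{1/2}$ on $U',U''$. We have $a_y\tau(w)a_y^{-1}=\tau(y^{-1/2}w)$.

As $k$ varies, these maps generate the triangular group $T$. It acts simply transitively on $\Omega$, as does its adjoint group, and $Q(tZ,t\tilde Z)=tQ(Z,\tilde Z)$. Together with the translations it generates a solvable group $S$ that acts simply transitively on $D$. Composition with elements of $S$ commutes with $P_\beta$. We identify $g\in S$ with $go\in D$.

Let $\chi_k$ be the character of $S$ that equals $y$ on the $k$th dilation $a_y$ and $1$ on all other generators. Up to a constant, $\mu_\alpha$ is $\prod\chi_k^{\alpha+\mathfrak g}$ times left Haar measure. Counting weights gives $\det\operatorname{Ad}(a_y)=y^{1+b+2m-2m_k}$. Hence, for a right Haar measure $d_rg$,
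$$d\mu_\alpha=\omega\,d_rg,\qquad\omega=\prod_k\chi_k^{\alpha+1+2m_k},\qquad\|\phi(\cdot\,s)\|_{L^p(\mu_\alpha)}=\omega(s)^{-1/p}\|\phi\|_{L^p(\mu_\alpha)}.\tag{8}$$

Write $\chi_k(te)=\chi_k(t)$, so that $\Delta=\prod\chi_k$ on $\Omega$. Gindikin's gamma integral [FK, Theorem VII.1.1], with the frame in reverse order, gives
$$\int_\Omega e^{-\operatorname{tr}Y}\prod_k\chi_k(Y)^{s_k}\,dY<\infty\iff s_k>-1-m_k\ \text{ for all }k.\tag{9}$$
By homogeneity, the same condition characterizes integrability of $\prod\chi_k^{s_k}$ on bounded subsets of $\Omega$.

### Transversality

Fix $k$ and put $d=2m_k$. Identify $(t,v)\in N$ with $\mathbf n(tc,v)$, $v\in U''$. Together with the $a_y$, this realizes the group $B$ of §2 inside $S$. Let
$$\mathcal H=\{\mathbf n(x,u)\tau(s):x\in V'\oplus V'',\ u\in U',\ s\in V''\}.$$
The subgroup $V'$ is central in $\mathcal H$. The quotient $W=\mathcal H/V'$ is the vector group $V''\oplus U'\oplus V''$, with coordinates $(s,u,x'')$. Conjugation by $B$ preserves $\mathcal H$ and its Haar measure, and fixes $V'$ pointwise.

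**Lemma 5.** *The action of $B$ on $W$ satisfies (2), with $|L_\zeta w|=|\zeta||w|$.*

*Proof.* The formula for $a_y$ is immediate. For $\zeta=\mathbf n(tc,v)$,
$$\zeta\tau(w)\zeta^{-1}=\mathbf n(tc,v)\,\mathbf n(-t\tau(w)c,-v-\rho(w)v)\,\tau(w).$$
Thus $L_\zeta w=-tw-Jw$, where $Jw=2\operatorname{Im}\Phi(v,\rho(w)v)\in V''$. For $\tilde w\in V''$,
$$\langle\Phi(v,\rho(w)v),\tilde w\rangle=(\rho(\tilde w)v|\rho(w)v).$$
The real part is $(\rho(w\tilde w)v|v)=\frac12\langle w,\tilde w\rangle|v|^2$. It follows that
$$\langle Jw,w\rangle=0,\qquad|\rho(w)v|^2=\tfrac12|w|^2|v|^2,\qquad2\Phi(v,\rho(w)v)=|v|^2w+iJw .$$
Since $\rho(w)v\in U'$, (6) gives $|v|^2\rho(w)v=-i\rho(Jw)v$. Taking norms gives $|Jw|=|v|^2|w|$. Hence $|L_\zeta w|^2=(t^2+|v|^4)|w|^2$. ∎

## 4. Decoupling for families of Fock spaces

We work on $D_k$ with $k\ge2$, and fix $2\le p<\infty$.

For $\eta\in\Omega_{k-1}$, let $\mathcal F_\eta$ be the Fock space of entire functions on $U'$ for the probability measure $c_\eta e^{-2(\rho(\eta)u|u)}du$. Its reproducing kernel is $e^{2(\rho(\eta)u|v)}$. For a compact set $A\subset\Omega_{k-1}$, let $\mathcal P_A$ consist of the functions
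$$G(z,u)=\int_A\int_{V''}e^{i\langle\tau(w)z,\eta\rangle}\phi_{\eta,w}\big((\tau(w)u)'\big)\,dw\,d\eta,\qquad\iint\|\phi_{\eta,w}\|_{\mathcal F_\eta}^2<\infty .$$
The integral converges on $D_k$, because the integrand is bounded by $\|\phi_{\eta,w}\|e^{-\langle\tau(w)Q(Z,Z),\eta\rangle}$ and the last factor is Gaussian in $w$. Put
$$\|G\|^p=\int_{\mathcal H}|G(ho)|^pdh,\qquad\text{so that}\qquad\|G\circ g\|^p=\int_{\mathcal H}|G(hgo)|^pdh\quad(g\in B).$$
For a function $f$ on $\mathcal H$, write $f^g(h)=f(ghg^{-1})$.

**Lemma 6.** *The space $\mathcal P_A$ is invariant under composition with $B$. There are Schwartz functions $\psi_g$ on $\mathcal H$, with seminorms locally bounded in $g\in B$, such that the operators $\mathcal T_gf(h)=\int f(hs)\psi_g(s)\,ds$ have the following properties:*

1. *If $G\in\mathcal P_A$ and $f(h)=G(ho)$, then $G(gho)=\mathcal T_g(f^g)(h)$.*
2. $\|\mathcal T_g\|_{L^2\to L^2}\le C_A\,\chi_k(g)^{-d/4}$.

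*Proof.* Composition with $a_y$ rescales $w$. For $\zeta=\mathbf n(tc,v)$, the map $\tau(w)\zeta\tau(w)^{-1}$ is a translation. So composition with $\zeta$ replaces $\phi_{\eta,w}(u)$ by a unimodular multiple of
$$e^{-2(\rho(\eta)u|v_1)-(\rho(\eta)v_1|v_1)}\phi_{\eta,w}(u+v_1),\qquad v_1=\rho(w)v .$$
This operation is unitary on $\mathcal F_\eta$, which proves invariance.

For $h=\mathbf n(x,u)\tau(s)$,
$$G(ho)=\iint e^{i\langle x,\eta+2\eta w\rangle}\phi_{\eta,w}(u)\,e^{-(\rho(\eta)u|u)-\operatorname{tr}\eta-\langle\eta,(w+s)^2\rangle}dw\,d\eta.\tag{10}$$
Multiplication by $\eta$ is positive definite on $V''$. So $(\eta,w)\mapsto\eta+2\eta w$ is a diffeomorphism onto $\Omega_{k-1}+V''$. Apply Plancherel's theorem in $x$, and then integrate in $u$ and $s$. This gives a smooth positive function $j$ on $\Omega_{k-1}$ such that
$$\int_{\mathcal H}G(ho)\overline{\tilde G(ho)}\,dh=\iint j(\eta)\,(\phi_{\eta,w}|\tilde\phi_{\eta,w})_{\mathcal F_\eta}\,dw\,d\eta.\tag{11}$$

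For real $\theta\in C_c^\infty(\Omega_{k-1})$, define the Hermitian kernel
$$\mathcal K_\theta(Z,\tilde Z)=\iint\theta(\eta)e^{-2\langle\tau(w)Q(Z,\tilde Z),\eta\rangle}dw\,d\eta .$$
A change of variable in $w$ gives
$$\mathcal K_\theta(gZ,g\tilde Z)=\chi_k(g)^{-d/2}\mathcal K_\theta(Z,\tilde Z)\qquad(g\in\mathcal HB).\tag{12}$$
The function $\mathcal K_\theta(\cdot,\tilde Z)$ belongs to $\mathcal P_{\operatorname{supp}\theta}$, with data
$$\phi_{\eta,w}(u)=\theta(\eta)\,e^{-i\langle\tau(w)\bar{\tilde z},\eta\rangle}\,e^{2(\rho(\eta)u|(\tau(w)\tilde u)')}.$$
For these data, the amplitude in (10) is smooth and compactly supported in $\eta$. It and all its derivatives have Gaussian decay in $(w,u,s)$. So $h\mapsto\mathcal K_\theta(ho,\tilde Z)$ is a Schwartz function, locally uniformly in $\tilde Z$.

Choose $\theta$ with $j\theta=1$ on $A$. By (11) and the reproducing property of $\mathcal F_\eta$,
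$$G(Z)=\int\mathcal K_\theta(Z,so)G(so)\,ds,\qquad\int\mathcal K_\theta(Z,so)\mathcal K_\theta(so,\tilde Z)\,ds=\mathcal K_{j\theta^2}(Z,\tilde Z).$$
Let $\mathcal R_g$ be the convolution operator on $\mathcal H$ with kernel $\mathcal K_\theta(hgo,\tilde ho)$. It sends $G(\cdot\,o)$ to $G(\cdot\,go)$. By (12), the kernel of $\mathcal R_g\mathcal R_g^*$ is
$$\mathcal K_{j\theta^2}(hgo,\tilde hgo)=\chi_k(g)^{-d/2}\mathcal K_{j\theta^2}(g^{-1}hg\,o,\,g^{-1}\tilde hg\,o).$$
Hence $\|\mathcal R_g\|=\chi_k(g)^{-d/4}\|\mathcal R_1\|$ on $L^2$. Define $\mathcal T_g$ by $\mathcal T_g(f^g)=(\mathcal R_gf)^g$. ∎

**Theorem 7.** *Let $\kappa=\max\{dp/4,\ d(p-1)/2-n\}$. For $G\in\mathcal P_A$, $R\ge1/2$ and $\varepsilon>0$,*
$$\int_{|\zeta|\le1}\|G\circ\zeta a_{1/R}\|^p\,d\zeta\le C_{A,\varepsilon}R^{\kappa+\varepsilon}\|G\|^p .$$

*Proof.* We fix a large $R$ and average $|G|^2$ over boxes much larger than the scale of $\psi_g$. On such boxes only the $L^2$ norm of $\mathcal T_g$ matters, and Theorem 3 applies. We then iterate.

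Use exponential coordinates $(x,\mathsf w)\in V'\times W$ on $\mathcal H$, in which
$$(x,\mathsf w)(\tilde x,\tilde{\mathsf w})=(x+\tilde x+\tfrac12[\mathsf w,\tilde{\mathsf w}],\,\mathsf w+\tilde{\mathsf w}).$$
For $L\ge1$ and $E\subset\mathcal H$, put
$$E_L=\{|x|\le L^3,\ |\mathsf w|\le L\},\qquad\mathsf N_E(f)=\Big(\int_{\mathcal H}\|f\|_{L^2(hE)}^p\,dh\Big)^{1/p}.$$
If $M$ left translates of $E_L$ cover $E$, then $\mathsf N_E\le M\mathsf N_{E_L}$. Uniformly in $L$, we can take $M=C$ for $E=E_{2L}$, and $M=C(1+|s|)^{C_0}$ for $E=E_Ls$.

In Steps 1 and 2, $g=\zeta a_{1/R}$ with $|\zeta|\le1$, and $L$ is sufficiently large in terms of $R$. The constants $C,C_\varepsilon$ depend on neither $R$ nor $L$.

**Step 1: local orthogonality.** We claim that
$$\mathsf N_{E_L}(\mathcal T_gf)\le CR^{d/4}\,\mathsf N_{E_L}(f).\tag{13}$$
Choose a compact set $O\subset\mathcal H$ such that $\int_{O^c}|\psi_g(s)|(1+|s|)^{C_0}ds\le1$ for all these $g$. By Minkowski's inequality, the part of $\psi_g$ outside $O$ contributes at most $C\mathsf N_{E_L}(f)$.

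The remaining operator has $L^2$ norm at most $CR^{d/4}+1$. For large $L$ we have $E_LO\subset E_{2L}$, so its output on $hE_L$ depends only on the restriction of $f$ to $hE_{2L}$. This proves (13).

**Step 2: incidences.** We claim that
$$\int_{|\zeta|\le1}\mathsf N_{E_L}(f^g)^p\,d\zeta\le C_\varepsilon R^{\varepsilon+((p/2-1)d/2-n)_+}\,\mathsf N_{E_L}(f)^p.\tag{14}$$
Note that $\mathsf N_{E_L}(f^g)=\mathsf N_{gE_Lg^{-1}}(f)$. Let $M=M(R)\ge1$ bound the norms of all these $g$ on $W$. For $h\in\mathcal H$, define a measure on $W$ by
$$d\nu_h(\mathsf w)=1_{|\mathsf w|\le2ML}\Big(\int_{|x|\le2L^3}|f(h\cdot(x,\mathsf w))|^2dx\Big)d\mathsf w .$$
In the regions considered, commutators and conjugation by $g$ change the central coordinate by $O_R(L^2)$. This is less than $L^3$ when $L$ is large. Therefore
$$\|f\|^2_{L^2(h(0,\mathsf w)gE_Lg^{-1})}\le\nu_h(\mathsf w+gL\mathbb B)\qquad(|\mathsf w|\le ML),$$
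$$\nu_h(\mathsf w+L\mathbb B)\le1_{|\mathsf w|\le3ML}\,\|f\|^2_{L^2(h(0,\mathsf w)E_{2L})}.$$
By Lemma 5, Theorem 3 applies to $\nu_h$ with $q=p/2$, after a dilation by $L$. Integrate the resulting inequality over $h$, and divide by the volume of $ML\mathbb B$. The ratio of the volumes of $3ML\mathbb B$ and $ML\mathbb B$ is $3^{\dim W}$, so (14) follows.

**Step 3: iteration.** Fix such an $L$. For $g\in B$, let $\Theta(g)=\mathsf N_{E_L}(h\mapsto G(gho))^p$. Apply Lemma 6, (13) and (14) to $G\circ g\in\mathcal P_A$. This gives
$$\int_{|\zeta|\le1}\Theta(g\zeta a_{1/R})\,d\zeta\le C_\varepsilon R^{\kappa+\varepsilon}\Theta(g).$$
Iterate this $\ell$ times. We have
$$\zeta_1a_{1/R}\cdots\zeta_\ell a_{1/R}=\zeta_1\zeta_*a_{R^{-\ell}},$$
where $\zeta_*$ depends only on $\zeta_2,\dots,\zeta_\ell$. For $R\ge9$ we have $|\zeta_*|^{1/2}\le\sum_{i\ge1}R^{-i/2}\le1/2$. So, as $\zeta_1$ varies, $\zeta_1\zeta_*$ covers $\{|\zeta|\le1/4\}$. Hence
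$$\int_{|\zeta|\le1/4}\Theta(\zeta a_{R^{-\ell}})\,d\zeta\le(C'_\varepsilon R^{\kappa+\varepsilon})^\ell\,\Theta(1).$$
Now fix $R$ so large that $C'_\varepsilon\le R^\varepsilon$.

We have $\Theta(g)\approx\|G\circ g\|^p$, with constants depending on $L$ but not on $g$. The upper bound is Hölder's inequality. For the lower bound, use $f=\mathcal T_1f$ for $f(h)=G(gho)$, and split the Schwartz function $\psi_1$ among left translates of $E_L$.

This proves the theorem at the scales $R^\ell$, on $\{|\zeta|\le1/4\}$, with $2\varepsilon$ in place of $\varepsilon$. Finally, Lemma 6 gives $\|G\circ g\|\le C\|G\|$ for $g$ in any compact set. This supplies the intermediate scales, and lets us cover $\{|\zeta|\le1\}$ by finitely many left translates of the smaller ball. ∎

For $k=1$, the group $\mathcal H$ is trivial and we take $\mathcal P_A$ to be the constants. Theorem 7 then holds trivially, with $d=\kappa=0$.

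## 5. Sufficiency on the Siegel domain

Define $\alpha'$ by $\alpha/p+\alpha'/p'=\beta$. Under the $\mu_\beta$ pairing, the dual of $L^p(\mu_\alpha)$ is $L^{p'}(\mu_{\alpha'})$, and $P_\beta$ is self-adjoint. Condition (1) says that
$$\alpha+1>\mathsf s(p)\quad\text{and}\quad\alpha'+1>\mathsf s(p').$$
So **we assume $p\ge2$ in §§5–6**. Then (1) reads
$$\alpha+1>\mathsf s(p),\qquad\beta+1>(\alpha+1)/p.\tag{15}$$

Let $\mathcal E$ be the class of functions
$$F(z,u)=\int_\Omega e^{i\langle z,\xi\rangle}f(\xi,u)\,d\xi,$$
where $f$ is continuous, entire in $u$, of size $O(e^{C|u|})$, and zero for $\xi$ outside a compact subset of $\Omega$. This class is invariant under $S$. For a continuous function $\sigma$ on $\Omega$, let $M_\sigma F$ be obtained by multiplying $f$ by $\sigma(\xi)$. Define
$$\mathcal V_\sigma F(g)=M_\sigma(F\circ g)(o),\qquad[F]_\sigma=\|\mathcal V_\sigma F\|_{L^p(S,\mu_\alpha)} .$$
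Thus $[F]_1=\|F\|_{L^p(\mu_\alpha)}$. If $g=\mathbf n(x,v)t$ with $t\in T$, then
$$\mathcal V_\sigma F(g)=(M_{\sigma\circ t^*}F)(go).\tag{16}$$

We regard functions on $\Omega_k$ as functions on $\Omega$ through orthogonal projection. The corresponding multipliers commute with restriction to $D_k$, and restriction maps $\mathcal E$ into the analogous class on $D_k$.

**Proposition 8.** *Assume that $\alpha+1>\mathsf s(p)$. Let $1\le k\le r$ and $\theta\in C_c^\infty(\Omega_{k-1})$, with $\theta=1$ if $k=1$. Then there is $\theta_*\in C_c^\infty(\Omega_k)$ such that $[F]_\theta\le C[F]_{\theta_*}$ for all $F\in\mathcal E$.*

*Proof.* Use the coordinates $(\eta,w,\lambda)\in\Omega_{k-1}\times V''\times(0,\infty)$ on $\Omega_k$ given by
$$\xi=\tau(w)^*\eta+\lambda c=\eta+2\eta w+(\langle\eta,w^2\rangle+\lambda)c .$$
For $t=\tau(s)a_y$, the adjoint acts by
$$t^*(\eta,w,\lambda)=(\eta,\,y^{1/2}(w+s),\,y\lambda).\tag{17}$$
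Choose $\varphi\in C_c^\infty(0,\infty)$ with $\int_0^\infty\varphi(R)e^{-R}dR/R=1$. Then
$$\theta(\eta)=\theta(\eta)\varphi_0(\lambda)+\int_1^\infty\sigma_R\,\frac{dR}R,\qquad\sigma_R=\theta(\eta)\varphi(R\lambda)e^{-R\lambda},\tag{18}$$
where $\varphi_0$ is smooth, vanishes near $0$, and equals $1$ near infinity. Put $\vartheta_y=\theta(\eta)\varphi(\lambda/y)$.

**Step 1.** We show that, for $R\ge1$,
$$[F]^p_{\sigma_R}\le C_\varepsilon R^{\kappa+\varepsilon-(\alpha+1+d)}\int_{1/2}^4[F]_{\vartheta_y}^p\,dy.\tag{19}$$
First work on $D_k$. After a change of variables, $F_R=M_{\theta(\eta)\varphi(R\lambda)}F$ has the form
$$F_R(z,u)=\iiint e^{i\langle\tau(w)z,\eta\rangle+i\lambda\langle z,c\rangle}f_R\big(\eta,w,\lambda;(\tau(w)u)',u''\big)\,d\lambda\,dw\,d\eta .$$
For $P=(z_0,u_0)\in\mathbb C\times U''$, let $G_P\in\mathcal P_{\operatorname{supp}\theta}$ be the function with data
$$\phi_{\eta,w}=\int e^{i\lambda z_0}f_R(\eta,w,\lambda;\,\cdot\,,u_0)\,d\lambda .$$
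Then $G_P(Z)$ is holomorphic in $P$. With $\pi(z,u)=(\langle z,c\rangle,u'')$,
$$F_R(Z)=G_{\pi Z}(Z),\qquad M_{\sigma_R}F(Z)=G_{\pi Z+(iR,0)}(Z).$$

The map $\pi$ is $\mathcal H$-invariant. Through $\pi$, the group $B$ acts holomorphically and simply transitively on $\{\operatorname{Im}z_0>|u_0|^2\}$. Write $G_{[g]}=G_{\pi(go)}$. For $h\in\mathcal H$, $g\in B$ and $\zeta\in N$, we get
$$F_R(hgo)=G_{[g]}(hgo),\qquad M_{\sigma_R}F(h\zeta o)=G_{[\zeta a_{R+1}]}(h\zeta o).$$
The sub-mean value inequality in $P$, transported by $\zeta a_R$, gives
$$|G_{[\zeta a_{R+1}]}(Z)|^p\le C\int_{1/2}^4\int_{|\zeta_1|\le1}|G_{[\zeta a_{Ry}\zeta_1^{-1}]}(Z)|^p\,d\zeta_1\,dy .$$

Write $g=\zeta a_{Ry}\zeta_1^{-1}=\tilde\zeta a_{Ry}$. The substitution $\zeta\mapsto\tilde\zeta$ preserves Haar measure, and $\zeta=g\zeta_1a_{1/(Ry)}$. Let $\mathcal M=\mathcal HN$. Put $Z=h\zeta o$, integrate over $h$ and $\zeta$, and apply Theorem 7 to $G_{[g]}\circ g$. Using (16) and (17), we obtain
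$$\begin{aligned}\int_{\mathcal M}|\mathcal V_{\sigma_R}F(s)|^pds&\le C\int_{1/2}^4\int_N\int_{|\zeta_1|\le1}\|G_{[g]}\circ g\zeta_1a_{1/(Ry)}\|^p\,d\zeta_1\,d\tilde\zeta\,dy\\&\le CR^{\kappa+\varepsilon}\int_{1/2}^4\int_N\|G_{[g]}\circ g\|^p\,d\tilde\zeta\,dy\\&=CR^{\kappa+\varepsilon}\int_{1/2}^4\int_{\mathcal M}|\mathcal V_{\vartheta_y}F(sa_{Ry})|^p\,ds\,dy .\end{aligned}$$

Apply this to $(F\circ g_0)|_{D_k}$ for each $g_0\in S$. The group $\mathcal M$ is closed and unimodular, and $\mu_\alpha$ is right $\mathcal M$-invariant. So $\mu_\alpha$ disintegrates into Haar measures on the cosets $g_0\mathcal M$. Integrate over the cosets, and use (8) with $\omega(a_{Ry})=(Ry)^{\alpha+1+d}$. This proves (19).

Since $0\le m_k\le m$,
$$\kappa-d=\max\{m_k(p/2-2),\ m_k(p-3)-b-1\}\le\mathsf s(p)<\alpha+1 .$$
So the exponent in (19) is negative for small $\varepsilon$. By (18) and Minkowski's inequality, it remains to prove $[F]_\sigma\le C[F]_{\theta_*}$ uniformly for $\sigma=\theta\varphi_0$ and for $\sigma=\vartheta_y$, $1/2\le y\le4$.

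**Step 2.** Choose a real function $\theta_*=\tilde\theta(\eta)\psi(w,\lambda)\in C_c^\infty(\Omega_k)$, with $\tilde\theta=1$ on $\operatorname{supp}\theta$ and $\iint\psi^2\,dw\,d\lambda/\lambda=1$. For $t=\tau(s)a_y$, let $dt=y^{d/2}ds\,dy/y$. By (17), $\int\theta_*(t^*\xi)^2dt=1$ on $\operatorname{supp}\sigma$. Define
$$\Psi_t(\xi)=\sigma(\xi)\,\theta_*(t^*\xi)\,e^{\operatorname{tr}t^*\xi-\operatorname{tr}\xi}=\int_{V_k}\hat\Psi_t(x)e^{i\langle x,\xi\rangle}dx .$$
Substitution in the definitions gives
$$\mathcal V_\sigma F(g)=\iint\hat\Psi_t(x)\,\mathcal V_{\theta_*}F(g\,\mathbf n(x,0)\,t)\,dx\,dt .$$

On $\operatorname{supp}\Psi_t$ we have $\lambda\gtrsim1$, $y\lambda\approx1$ and $|w+s|\lesssim y^{-1/2}$. Hence $y\lesssim1$ and
$$\operatorname{tr}\xi\gtrsim|w|^2+\lambda\gtrsim|s|^2+1/y,$$
while $\operatorname{tr}t^*\xi$ is bounded. Differentiation, and the volume of the support, cost only powers of $1+|s|+1/y$. So $\|\hat\Psi_t\|_1\le Ce^{-c_0(|s|^2+1/y)}1_{y\le C}$ for some $c_0>0$. Minkowski's inequality and (8) give $[F]_\sigma\le C[F]_{\theta_*}$. ∎

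*Proof of sufficiency on $D$.* Assume (15). Applying Proposition 8 for $k=1,\dots,r$ gives $\theta\in C_c^\infty(\Omega)$ such that
$$\|F\|_{L^p(\mu_\alpha)}\le C[F]_\theta\qquad(F\in\mathcal E).\tag{20}$$

Let $dt$ now denote left Haar measure on $T$. Choose $0\le\psi\in C_c^\infty(\Omega)$ with $\int_T\psi(t^*\xi)\,dt=1$; the integral does not depend on $\xi$. For a compact exhaustion $(T_\ell)$ of $T$, put $\psi_\ell(\xi)=\int_{T_\ell}\psi(t^*\xi)\,dt$. Then $\psi_\ell\uparrow1$. The functions $\psi_\ell\circ t^*$, for all $\ell$ and all $t\in T$, form a bounded subset of $C^\infty(\Omega)$.

Let $K^\sigma$ be the kernel obtained by inserting $\sigma(\xi)$ in (7). For bounded, compactly supported $f$, set
$$F_\ell=\int K^{\psi_\ell}(\cdot,Z)f(Z)\,d\mu_\beta(Z).$$
Then $F_\ell\in\mathcal E$ and $F_\ell\to P_\beta f$ pointwise. For $g\in S$ with linear part $t\in T$, a change of variables gives
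$$\mathcal V_\theta F_\ell(g)=\int_DK^\sigma(o,Z)f(gZ)\,d\mu_\beta(Z),\qquad\sigma=\theta\cdot(\psi_\ell\circ(t^*)^{-1}).$$

These $\sigma$ lie in a bounded subset of $C_c^\infty(\Omega)$. For $Z=\mathbf n(x,u)(iY,0)$ we have $2Q(o,Z)=e+Y+\Phi(u,u)+ix$. Integration by parts therefore gives, for every $M$,
$$|K^\sigma(o,Z)|\le C_M(1+|x|)^{-M}e^{-c_0(\operatorname{tr}Y+|u|^2)} .$$
By Minkowski's inequality and (8),
$$[F_\ell]_\theta\le C\|f\|_{L^p(\mu_\alpha)}\int_\Omega e^{-c_0\operatorname{tr}Y}\prod_k\chi_k(Y)^{\beta-(\alpha+1+2m_k)/p}\,dY .$$
The integral is finite by (9), because $p\ge2$ and $\beta+1>(\alpha+1)/p$. Now (20) and Fatou's lemma give $\|P_\beta f\|_{L^p(\mu_\alpha)}\le C\|f\|_{L^p(\mu_\alpha)}$. ∎

## 6. Necessity on the Siegel domain

The two obstructions, kernel integrability and randomization, are of a known kind [BBGR, CP1]. We include a short proof that covers the endpoints. Suppose that $p\ge2$ and that $P_\beta$ is bounded on $L^p(\mu_\alpha)$.

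**Kernel integrability.** By the mean value property, as in [BEY, §8.1], there is $\phi\in C_c(D)$ with
$$P_\beta\phi=K(\cdot,o)=c\,\Delta\Big(\frac{z+ie}{2i}\Big)^{-\beta-\mathfrak g}.$$
So $K(\cdot,o)\in L^p(\mu_\alpha)\cap L^{p'}(\mu_{\alpha'})$. Its modulus is bounded below on bounded subsets of $D$, so (9) forces $\alpha>-1$ and $\alpha'>-1$. The latter is the second condition in (15).

By $T$-homogeneity, integration in $u$ sends $\mu_{\alpha'}$ to a multiple of $\Delta(\operatorname{Im}z)^{\alpha'+b}dz$ on $V+i\Omega$. On this tube, $|\Delta(z+ie)|^{-s}\Delta(\operatorname{Im}z)^{t}$ is integrable if and only if $t>-1$ and $s>t+3m+2$ [BBGRS, §2.2]. Therefore
$$p'(\beta+\mathfrak g)>\alpha'+\mathfrak g+m .$$
Since $p'\beta-\alpha'=\alpha/(p-1)$, this says that $\alpha+1>m(p-3)-b-1$.

**Randomization.** Let $q=p/2$. By the Marcinkiewicz–Zygmund theorem, $P_\beta$ is bounded on Hilbert-space-valued $L^p(\mu_\alpha)$. Take $0\le f\in C_c(S)$, and apply this to the family $f(s)^{1/2}\,\phi\circ s^{-1}$, indexed by $s\in S$ with left Haar measure. Since $P_\beta$ commutes with $S$, a change of variables gives
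$$\Big\|\int f(\cdot\,s^{-1})|K(so,o)|^2d_rs\Big\|_{L^q(\mu_\alpha)}\le C\Big\|\int f(\cdot\,s^{-1})|\phi(so)|^2d_rs\Big\|_{L^q(\mu_\alpha)}\le C\|f\|_{L^q(\mu_\alpha)} .$$

The group $S$ is solvable, hence amenable. By Reiter's property there are nonnegative $f_i\in C_c(S)$, of norm one in $L^q(d_rs)$, that are asymptotically invariant under right translations, uniformly on compact sets. Testing with $f=\omega^{-1/q}f_i$ yields
$$\int_S|K(so,o)|^2\,\omega(s)^{1/q}\,d_rs<\infty .$$
So $\omega^{1/q-1}$ is $\mu_\alpha$-integrable on bounded subsets of $D$. The condition in (9) for $k=r$ gives
$$\alpha+(2/p-1)(\alpha+1+2m)>-1-m,$$
that is, $\alpha+1>m(p/2-2)$.

All the conditions in (15) are therefore necessary. This proves Theorem 1 on $D$. ∎

## 7. The bounded realization

We show that boundedness on $D$ and on $\mathcal D$ are equivalent, following the idea of the transfer principle in [BB].

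The Cayley transform $\mathcal C:\mathcal D\to D$ has complex Jacobian $c\,J^{-\mathfrak g}$, where $J(z)=\mathsf h(z,e)$. This is a polynomial with $J(0)=1$ and no zeros in $\mathcal D$. The inverse $\mathcal C^{-1}$ extends holomorphically near $0$, with $\mathcal C^{-1}(0)=-e$ and $J(-e)=2^r$.

The transformation law for Bergman kernels gives
$$\Delta(Q(\mathcal Cz,\mathcal Cw))=\frac{c\,\mathsf h(z,w)}{J(z)\overline{J(w)}} .$$
Consequently
$$\mathcal C^*\mu^D_\alpha=c\,|J|^{-2(\alpha+\mathfrak g)}\mu^{\mathcal D}_\alpha,\qquad(P^D_\beta f)\circ\mathcal C=J^{\beta+\mathfrak g}P_\beta^{\mathcal D}\big(J^{-\beta-\mathfrak g}\,f\circ\mathcal C\big).$$
On $O_\epsilon=\{z\in\mathcal D:|J(z)|>\epsilon\}$, all these factors are bounded above and below. Thus
$$1_{O_\epsilon}P^{\mathcal D}_\beta1_{O_\epsilon}\text{ is bounded}\iff1_{\mathcal CO_\epsilon}P^D_\beta1_{\mathcal CO_\epsilon}\text{ is bounded}.\tag{21}$$

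Suppose that $P_\beta^{\mathcal D}$ is bounded. For small $\epsilon$, the set $\mathcal CO_\epsilon$ contains all points of $D$ near $0$. The dilations $(z,u)\mapsto(Rz,R^{1/2}u)$ commute with $P_\beta^D$ and multiply $\mu_\alpha$ by constants. Dilating (21) and letting $R\to\infty$ shows that $P^D_\beta$ is bounded.

Conversely, suppose that $P^D_\beta$ is bounded. Let $\mathsf K$ be the identity component of the group of linear automorphisms of $\mathcal D$. It preserves $\mu_\alpha$ and commutes with $P_\beta^{\mathcal D}$. For $z\in\overline{\mathcal D}$, the real analytic function $k\mapsto J(kz)$ on $\mathsf K$ has average $1$ over the circle subgroup, so it is not identically zero. Hence, for any $z,w\in\overline{\mathcal D}$, some $k\in\mathsf K$ satisfies $J(kz)J(kw)\ne0$.

By compactness of $\overline{\mathcal D}\times\overline{\mathcal D}$, we can partition $\mathcal D$ into finitely many measurable sets $A_i$ so that each union $A_i\cup A_j$ lies in some $k^{-1}O_\epsilon$. By (21), every operator $1_{A_i}P_\beta^{\mathcal D}1_{A_j}$ is bounded. So is their sum $P^{\mathcal D}_\beta$.

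This completes the proof of Theorem 1. Corollary 2 is the case $\alpha=\beta$. ∎
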